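# A local limit theorem and prime values for characteristic polynomials of random integral matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be an $n\times n$ matrix with i.i.d. bounded integer entries, for instance uniform in $\{0,1\}$, and let $\chi_A$ be its characteristic polynomial. Let $F$ be a squarefree polynomial of bounded degree whose roots are at most slightly larger than $\sqrt n$. We prove that $\chi_A \bmod F$, together with the entire cokernel of $A-x$ over $\mathbb Z[x]/(F)$, follows the Haar model at all primes simultaneously, with total variation error $\exp(-n^c)$. We deduce a Hardy–Littlewood asymptotic for the values of $\chi_A$. We also deduce that, in explicit ranges, almost every $\chi_A$ satisfies Chowla's conjecture and the Bateman–Horn conjecture over the Gaussian integers. The proof combines an exposure process with entropy sumset inequalities.

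## 1. Introduction

The cokernel of a large random integral matrix tends to forget the law of the entries. Wood [21] proved this at any fixed finite set of primes. Lee [11] and Cheong–Yu [4] extended her theorem to several shifts $A-t$ and to polynomials in $A$. Shen [18] obtained convergence rates for matrices with symmetries, using the exposure process of Maples [12] and Ferber–Jain–Sah–Sawhney [7], and asked for quantitative results involving all primes. Nguyen–Wood [15, 16] had determined some such global statistics, notably cyclicity. Their method excludes a drop of two in the rank modulo a large prime, but it does not describe the large prime factors of a determinant.

The underlying obstacle is one of entropy. A new column carries $O(n)$ bits, whereas $\chi_A(t)=\det(t-A)$ has about $n\log n$ digits. One exposure step therefore cannot be close to the uniform transition.

We overcome this obstacle for several values of $\chi_A$ at once. This gives access to two classical conjectures on values of polynomials: that of Bateman–Horn on primes, and that of Chowla on the Liouville function $\lambda$. Skorobogatov–Sofos [19] and Browning–Sofos–Teräväinen [2] proved averaged versions for fixed degree and large coefficients. Kotsovolis–Woo [10] counted prime determinants of matrices of fixed size with large entries. Here the entries are bounded and the degree grows. In this regime the closest work we rely on for comparison concerns the irreducibility of $\chi_A$ [6, 7].

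**Definition 1.1.** Fix a finitely supported probability measure $\mu$ on $\mathbb Z$ with $\mu(0),\mu(1)>0$, and let $A$ be an $n\times n$ matrix with i.i.d. entries of law $\mu$. Fix $\ell\ge1$ and put $\varepsilon=1/(100\ell^2)$. A polynomial $F\in\mathbb Z[x]$ is *admissible* if it is monic and squarefree of degree $\ell$, and all its roots have absolute value at most $n^{1/2+\varepsilon}$.

Put $\mathcal O=\mathbb Z[x]/(F)$, identified with $\mathbb Z^\ell$ by coefficients, and $d=\det(A-x)\in\mathcal O$. If $F=\prod(x-t_i)$, then $d$ records the integers $\chi_A(t_i)$. The $\mathcal O$-module $\operatorname{Cok}(A-x)$ records the groups $\operatorname{Cok}(A-t_i)$.

The comparison model is as follows. Let $U$ be a Haar-distributed $n\times(n-1)$ matrix over $\widehat{\mathcal O}=\mathcal O\otimes\widehat{\mathbb Z}$. Its maximal minors almost surely generate the closure of an ideal $\mathfrak a\subset\mathcal O$ of finite index. Let $\mathbf g$ be a standard Gaussian in $\mathcal O_{\mathbb R}=\mathcal O\otimes\mathbb R$, with $A,U,\mathbf g$ independent. Given $\delta>0$, let $d'$ be the point of $\mathfrak a$ nearest to $(1+\delta\mathbf g)d$. Let $y$ be a Haar column conditioned on $\det(U|y)=d'$. Thus the model keeps only the leading digits of $d$, and all of its arithmetic comes from Haar measure.

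**Theorem 1.2.** *There are $c>0$ and $\delta=\delta_n\in[\exp(-n^{1/10}),\exp(-n^c)]$ such that, uniformly over admissible $F$,*
$$d_{TV}\Big(\big(d,\operatorname{Cok}(A-x)\big),\big(d',\operatorname{Cok}(U|y)\big)\Big)=O(\exp(-n^c)).$$

The case $\ell=1$ concerns a single determinant. The following applications depend on $\ell\ge2$.

**Corollary 1.3.** (Hardy–Littlewood) *Let $t_1,\dots,t_\ell$ be distinct integers with $|t_i|\le\sqrt n$, occupying $\nu_p$ classes modulo $p$. The probability that all $|\chi_A(t_i)|$ are prime is*
$$\Big(1+O\big(\tfrac1{\log n}\big)\Big)\Big(\frac2{n\log n}\Big)^{\ell}\prod_p\Big((1-p^{-1})^{-\ell}\prod_{i\ge1}(1-p^{-i})^{\nu_p}\Big).$$

**Corollary 1.4.** (Chowla) *Fix distinct integers $h_1,\dots,h_l$, and let $X\to\infty$ with $X\le\sqrt n$. Then $X^{-1}\sum_{1\le t\le X}\prod_i\lambda(\chi_A(t+h_i))\to0$ in probability.*

**Corollary 1.5.** (Bateman–Horn over $\mathbb Z[i]$) *Let $X=n^{1/2+1/1600}$ and $\mathcal D=\{t\in\mathbb Z[i]:X/2<|t|\le X,\ \operatorname{Im}t>0\}$. Then*
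$$\#\{t\in\mathcal D:\chi_A(t)\text{ is a Gaussian prime}\}=(\mathfrak S+o(1))\frac{2|\mathcal D|}{\pi n\log X},\qquad \mathfrak S=\prod_{\mathfrak p\mid p,\ p\le\frac14\log n}\frac{1-\omega(\mathfrak p)/\operatorname{Nm}\mathfrak p}{1-1/\operatorname{Nm}\mathfrak p}.$$
*Here $\omega(\mathfrak p)$ is the number of roots of $\chi_A$ modulo $\mathfrak p$, and $o(1)$ tends to zero in probability. The mean of $\mathfrak S$ is bounded below, and its second moment is bounded above.*

### 1.1. A brief summary of our method

We follow the cokernel of a growing corner of $A-x$, marked with the images of several rows and columns lying outside the corner. A potential measures the entropy that this marked module lacks in comparison with the Haar model.

Enlarging the corner turns some marks into images of coordinate vectors and leaves the potential unchanged. We then exchange each of them for the image of a fresh random column. A fresh column is a sum of coordinate vectors, so it has at least as much entropy. If it has hardly more, then its law has small additive doubling. A sum of polylogarithmically many dilates of fresh columns is equidistributed, so small doubling forces equidistribution. Hence the potential contracts.

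Several ingredients are borrowed:

- the entropy sumset calculus, from Kaimanovich–Vershik, Madiman and Tao [20], and its use for dilates, from Bukh [3] and Gowers–Green–Manners–Tao [8];
- approximate independence after revealing a random number of marks, which is the pinning argument of Montanari [14];
- conditioning on small real cells, in the manner of Hochman's component measures;
- in Section 3, decoupling [5], least common denominators [17], the replacement of columns by sparser ones [9], and the tracking of large primes [15].

### 1.2. Further questions

We do not treat symmetric or alternating matrices. We also do not prove Bateman–Horn over $\mathbb Z$. That would require shifts larger than $n\log n$, beyond the range of Proposition 3.2.

### 1.3. Outline of the paper

Section 2 fixes conventions, and Section 3 proves the non-sparsity estimates. Section 4 defines the potential, and Section 5 proves the exchange inequality. Section 6 proves Theorem 1.2, and Section 7 deduces the corollaries.

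### 1.4. Notations

The constants $c,C$ depend only on $\mu$ and $\ell$, and $n$ is large. For a real vector, $|\xi|$ is its Euclidean norm. We write $\|\xi\|$ and $\|\xi\|_\infty$ for its Euclidean and sup distances to the integer lattice. We put $e(u)=e^{2\pi iu}$. The letters $H,h,I$ denote entropy, differential entropy and mutual information.

## 2. Preliminaries

### 2.1. Parameters

Put $\rho=n^{1/2+\varepsilon}$, $r=n^\varepsilon$, $r_1=n^{(\ell+2)\varepsilon}$, and
$$k=\lceil n^\gamma\rceil,\qquad K=k^2,\qquad k_1=k^{13},\qquad k_{i+1}=k_i^{10},$$
where $\gamma>0$ is so small that $k_8\le r$.

A quantity is *negligible* if it is $O(\exp(-ck^{1/2}))$. The signs $\approx$ and $\lesssim$ allow a negligible additive error. An event holds *almost always* if it fails with negligible probability.

Since $1\le|\operatorname{disc}F|\le n^C$, the norm of $f\in\mathcal O_{\mathbb R}$ agrees with $\max_{F(t)=0}|f(t)|$ up to a factor $n^C$. For the same reason, $\mathcal O$ has index at most $n^C$ in the maximal order.

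Let $y$ have i.i.d. entries of law $\mu$, and put $\alpha=\min(\mu(0),\mu(1))$. Then $\phi(\xi)=\mathbf E\,e(\xi\cdot y)$ satisfies $|\phi(\xi)|\le\exp(-c\|\xi\|^2)$. Over any field, $y$ lies in an affine subspace of codimension $s$ with probability at most $(1-\alpha)^s$ (Odlyzko's bound).

### 2.2. Entropy

For $V$ with coordinates in $\mathcal O_{\mathbb R}$, write $V^\eta=V+\eta\mathbf g$, with fresh Gaussian noise in each coordinate. Let $h_\eta=\ell\log(\eta\sqrt{2\pi e})$ be the entropy of one noise coordinate. We use the following facts throughout.

1. Our discrete variables take at most $\exp(n^C)$ values. A negligible change in total variation therefore changes their conditional entropies negligibly: couple the two laws and condition on whether the coupling succeeds. In particular, we may restrict to events that hold almost always.
2. (Gibbs) For weights $\nu_V$ of total mass at most one, $H(Y|V)\le-\mathbf E\log\nu_V(Y)$. The same holds for densities.
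3. Conditioning on separate noisy observations of $Y$ and $Y'$ does not increase $I(Y;Y')$.

We say that $R'$ can be *simulated* from $R$ if it is a function of $R$ and independent noise, up to a negligible change in the joint law with the other variables. For example, Gaussian noise of scale $\tau$ absorbs an independent error of size $\tau e^{-k}$.

**Lemma 2.1.** *Let $\omega_1,\dots,\omega_t$, with $t\ge k$, be i.i.d. with a fixed finitely supported law. Let $f$ be a symmetric function of them with $0\lesssim f\le n^C$. For each possible value $v$,*
$$|\mathbf E(f\mid\omega_1=v)-\mathbf Ef|\lesssim k^{-1/4}\mathbf Ef.$$

*Proof.* Let $N_v$ count the occurrences of $v$. By symmetry, $\mathbf E(f\mid\omega_1=v)=\mathbf E(fN_v)/\mathbf EN_v$. Now apply Hoeffding's inequality to $N_v$. ∎

## 3. The non-sparsity estimates

Let $B$ be an $N_1\times N_2$ matrix with i.i.d. entries of law $\mu$, where $n-k_1\le N_2\le N_1\le n+k_1$. Pad it with zero columns to make it square, and call the coordinates beyond $N_2$ the *boundary*.

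Let $\Xi:f\mapsto\xi_f$ be an additive map from $\mathcal O$ to row vectors in $\mathbb R^{N_1}$, extended linearly to $\mathcal O_{\mathbb R}$. It is a *solution* if the first $N_2$ coordinates of $\xi_{xf}-\xi_fB$ vanish for all $f\in\mathcal O$. It is a *solution modulo 1* if they are integers. Let $\mathcal V$ be the space of solutions.

Solutions modulo 1, taken up to integer-valued maps, are the characters of the cokernel of the first $N_2$ columns of $B-x$. Such a character takes the value $\xi_1\cdot y$ on an integer column $y$.

In this section $\mathcal O_{\mathbb R}$ carries the norm with orthonormal basis $f_l=(x/\rho)^l$, $0\le l<\ell$. Then $|ff'|\le C|f||f'|$. We write $|\Xi|$ for the operator norm. With $b_i=\xi_{x^i}-\xi_{x^{i-1}}B$, the identity $\xi_F=0$ reads
$$\xi_1F(B)+\sum_{i=1}^\ell b_iF_i(B)=0,\tag{3.1}$$
where $F_i\in\mathbb Z[x]$ is monic of degree $\ell-i$.

**Lemma 3.1.** *Let $l\le\ell$, and let $u$ have at most $n^{1/2}$ nonzero coordinates. Let $Q(B)$ be a vector of polynomials of degree less than $l$ in the entries. With probability $1-O(e^{-cn})$, the vector $w=uB^l+Q(B)$ satisfies*
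$$|w|\ge cn^{l/2}|u|,\qquad\|w\|_\infty\ge c\|u\|_\infty.$$
*Moreover, with probability $1-O(e^{-cn})$, all $u_0,\dots,u_\ell$ supported on a common set of size at most $n^{1/2}$ satisfy*
$$\max_l\|u_l\|_\infty\le n^C\Big\|\sum_lu_lB^l\Big\|_\infty.\tag{3.2}$$

*Proof.* Put $P_0=\operatorname{supp}u$, and choose disjoint sets $P_1,\dots,P_l\subset[N_2]\setminus P_0$ of size $\asymp n$. Take two independent copies of each block $B_{P_{i-1}\times P_i}$, with difference $\Delta_i$. By repeated Cauchy–Schwarz, an event of probability $p$ holds for all $2^l$ choices of copies with probability at least $p^{2^l}$.

The alternating sum of the resulting vectors $w|_{P_l}$ is $u\Delta_1\cdots\Delta_l$. Except with probability $O(e^{-cn})$, each $\Delta_i$ multiplies the norm by at least $c\sqrt n$, by Paley–Zygmund. With the same probability it multiplies $\|\cdot\|_\infty$ by at least $1/2$, because its entries take both values $0$ and $1$. This proves the first assertion.

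For (3.2), subtract integer vectors and multiply by an integer, so that the left side is at least $1/4$. Take the largest $l$ with $\|u_l\|_\infty\ge n^{-3\ell l}/4$. The terms of higher degree then contribute $o(\|u_l\|_\infty)$. Round the other coefficients to a grid of mesh $n^{-C}$, and take a union bound over the $\exp(O(n^{1/2}\log n))$ possibilities. ∎

**Proposition 3.2.** *With probability $1-O(e^{-cn})$, every $\Xi\in\mathcal V$ satisfies $|\Xi|\le n^C|\xi_1|$, and*
$$|\xi_1|\ge r_1,\quad|\Xi|\le e^{k_7}\quad\Longrightarrow\quad\|\xi_1\|>10r.$$
*In particular, every nonzero integer-valued solution has norm at least $e^{k_7}/n$.*

*Proof.* For a solution, the $b_i$ are supported on the boundary. Applying (3.2) to a small multiple of (3.1) gives $|b_i|\le n^C|\xi_1|$, and hence the first claim.

Write $B=B^\circ+\bar\mu\mathbf 1^T\mathbf 1'$, where $\bar\mu$ is the mean of $\mu$ and $\mathbf 1'$ is the indicator of $[N_2]$. We may assume $\|B^\circ\|_{\rm op}\le C\sqrt n$. Suppose that $\Xi$ is a counterexample of minimal norm, and let $u_0$ be an integer vector nearest to $\xi_1$.

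**Case 1. $|u_0|\le n^{1/10}$.** Put $v=\xi_1-u_0$. Then $vF(B)=vF(B^\circ)+\sum_{l<\ell}\lambda_l\mathbf 1'B^l$ with scalars $|\lambda_l|\le n^C$. By (3.1),
$$|u_0B^\ell+Q(B)|\le C\rho^\ell r=o(n^{\ell/2}|u_0|).$$
Here $Q$ has degree less than $\ell$, and is determined by $u_0$, the $b_i$ and the $\lambda_l$. These parameters have a sufficiently fine net of size $\exp(n^{1/2})$. Lemma 3.1 excludes this case.

**Case 2. $|u_0|>n^{1/10}$.** Let $U_0\asymp|u_0|$ be dyadic. For $l=1,\dots,\ell-1$ in turn, choose a dyadic $U_l\asymp\max(r,\operatorname{dist}(\xi_{f_l},\operatorname{span}(u_0,\dots,u_{l-1})))$. Then choose $u_l$ within $r$ of $\xi_{f_l}$ from a net. For given scales, the number of choices is at most
$$e^{Ck_7}\Big(C(1+U_0/\sqrt n)\prod_{l\ge1}U_l/r\Big)^{N_1}.$$
Extend $f_l\mapsto u_l$ linearly to $f\mapsto\tilde u_f$. If $|f|\le c$, then $f\Xi$ is a solution of smaller norm. Minimality therefore gives
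$$|f|\le c,\quad|\tilde u_f|\ge2r_1\quad\Longrightarrow\quad\|\tilde u_f\|\ge9r.\tag{3.3}$$

On $[N_2]$, each $u_lB$ lies within $C\rho r$ of $\tilde u_{xf_l}+\lambda_l\mathbf 1'$, for some integer $|\lambda_l|\le n^C$. Fix a net point satisfying (3.3), and put $r'=\rho r/\sqrt n=n^{2\varepsilon}$. For a column $y$ and any targets $a_l$,
$$\mathbf E\exp\Big(-\pi\sum_l\frac{(u_l\cdot y-a_l)^2}{r'^2}\Big)\le r'^\ell\int e^{-\pi r'^2|f|^2}|\phi(\tilde u_f)|\,df\le\prod_l\frac{Cr'r_1}{U_l}.$$
For the last bound, integrate over $|\tilde u_f|\le2r_1$ one Gram–Schmidt coordinate at a time. The remaining region contributes $O(e^{-cr^2})$, by (3.3).

Multiply over the columns and apply Markov's inequality. Since $r'r_1(r'r_1/r)^{\ell-1}\le n^{1/20}$, the union bound is at most
$$e^{Ck_1k_7}\big(Cn^{1/20}(U_0^{-1}+n^{-1/2})\big)^{N_2}.$$
This is $O(e^{-cn})$, also after summing over the scales and the $\lambda_l$. ∎

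Fix $J=\lceil C_0\log n\rceil$, with $C_0$ large.

**Proposition 3.3.** *With probability $1-O(e^{-cn})$ the following holds for all $e^k\le L\le e^{k_6}$. Let $\Xi$ be a solution modulo 1. Suppose that for every $0\le l\le J$ there is $\Theta_l\in\mathcal V$ with $|\Theta_l|\le L$ and $\|2^l\xi_1-\Theta_l(1)\|\le3r$. Then $\Xi$ is congruent modulo 1 to a solution of norm at most $2L$.*

*Proof.* Write $2^l\xi_1-\Theta_l(1)\equiv v_l$ with $|v_l|\le3r$. The solution $\Theta'_l=\Theta_{l+1}-2\Theta_l$ satisfies $\|\Theta'_l(1)\|\le9r$. By Proposition 3.2, $|\Theta'_l(1)|<r_1$ and $|\Theta_l'|\le n^C$. Thus $w_l=v_{l+1}-2v_l+\Theta'_l(1)$ is an integer vector of norm at most $2r_1$.

Subtract $\Theta_0+\sum_{l<J}2^{-l-1}\Theta'_l$ from $\Xi$. By telescoping, we now have
$$\xi_1\equiv2^{-J}v_J-s,\qquad s=\sum_{l<J}2^{-l-1}w_l.$$
The vector $s$ has at most $4Jr_1^2$ nonzero coordinates, and the $b_i$ are integral off the boundary. By (3.1) and (3.2), $s$ and all the $b_i$ lie within $n^C2^{-J}$ of integer vectors. Hence $\Xi$ lies within $n^C2^{-J}$ of an integer-valued map. The difference is a solution modulo 1 so small that it is a solution. ∎

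**Corollary 3.4.** *Let $B$ be $m\times m$ with $|m-n|\le k_1/2$, and let $F(t)=0$. Almost always,*
$$\|(B-t)^{-1}\|_{\rm op}\le e^{2k},\qquad\log|\det(B-t)|=n\log\max(\sqrt n,|t|)+O(n).$$

*Proof.* Let $v$ be a unit vector annihilating all columns of $B-t$ but one, with $|\operatorname{Re}v|\ge1/2$. Then $f\mapsto\operatorname{Re}(f(t)v)$ is a solution for those columns. Apply Proposition 3.2 to its real multiples. By Esseen's inequality, the remaining column is almost always at distance at least $e^{-k}$ from the span of the others. This gives the first bound.

Hadamard's inequality gives the upper bound for the determinant. If $|t|\ge C\sqrt n$, all singular values but one are at least $|t|/2$, which gives the lower bound. Otherwise, multiply the distances of successive columns from the spans of the earlier ones. In codimension $s\ge k$ this distance is almost always at least $c\sqrt s$, by Talagrand's inequality. The last $k$ distances are at least $e^{-2k}$. ∎

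Call an $\mathcal O$-module *small* if it is generated by $k$ elements and killed by a positive integer at most $e^k$.

**Proposition 3.5.** *Let $B$ be $m\times(m+u)$, with $|m-n|\le k_1/2$ and $u\in\{1,K\}$. Let $T$ be the cokernel of $B-x$, where $x$ is subtracted along the main diagonal. Almost always $T$ is small, and $T=0$ if $u=K$.*

*Proof.* **Step 1. Large primes.** Expose the columns one at a time. After $l\le m$ columns, list the maximal ideals $\mathfrak m$ above primes $p>e^k$ modulo which these columns are dependent. All listed ideals contain the determinant of the square part. By Corollary 3.4, we may stop if there are more than $n^2$ of them.

We claim that for each listed $\mathfrak m$, the next column lies in the current span modulo $\mathfrak m$ with negligible probability. For $l\le m-k$ this is Odlyzko's bound.

For larger $l$, the ring $\mathcal O_{\mathfrak m}$ is a discrete valuation ring, so the current cokernel has $\mathfrak m$-torsion. Choose a character $\Xi$ killed by $\mathfrak m$ and nontrivial on torsion. No nonzero multiple of $\Xi$ is congruent to a solution. Let $\mathcal B=\{a\in\mathbb Z/p:\|a\xi_1\|\le r\}$ have density $\beta$.

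If $p\beta^{J+1}>1$, then some translates of $\mathcal B$, indexed by $0\le i\le J$, contain $2^ia$ for two distinct values of $a$. The difference of these values contradicts Proposition 3.3. Hence $\beta\le p^{-1/(J+1)}$. By Fourier inversion, $\xi_1\cdot y$ has no atom larger than $\beta+e^{-cr^2}$. This proves the claim.

Thus, almost always, the rank deficiency modulo each such $\mathfrak m$ never exceeds one during the first $m+1$ columns. So $|T|$ has no prime factor above $e^k$.

**Step 2. Characters of small order.** We show that almost always every nonzero character of the cokernel of the square part, of order $q\le e^{2k}$, has $\|\xi_1\|>r$.

Consider a counterexample. Its image $\mathcal X=\{\xi_f\}$ is a finite subgroup of the torus, and $\mathcal B=\{\omega\in\mathcal X:\|\omega\|\le r\}$ has at least two elements. Every $\omega\in\mathcal X$ satisfies $\omega F(B)\equiv0$, with $B$ the square part. By (3.2), no nonzero $\omega\in\mathcal X$ has $O(r^2)$ nonzero coordinates. Averaging $\|\omega\|^2$ shows that no nontrivial subgroup of $\mathcal X$ lies within $20r$ of zero. Kneser's theorem then gives $|20\mathcal B|\ge10|\mathcal B|$ for the 20-fold sumset.

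Fix a map $\Xi$ with these properties. Each column satisfies its equations with probability at most $2|\mathcal B|/|\mathcal X|$. Let $z$ have i.i.d. symmetric entries in $\{0,\pm1\}$, nonzero with probability $c/r^2$. Its characteristic function is nonnegative, and is at least $1/2$ on $20\mathcal B$. So $\mathcal X$ annihilates $z$ with probability at least $5|\mathcal B|/|\mathcal X|$.

Let $Z$ be a square matrix with such columns. The expected number of counterexamples of order $q$ is at most
$$2^{-m}\,\mathbf E|\ker(Z\bmod q)|^\ell\le2^{-m}\sum_{p\mid q}\sum_sq^{\ell s}n^se^{-cs^2/r^2}\le2^{-m}e^{Ck^2r^2}.$$
Here Odlyzko's bound controls the probability of corank $s$ modulo $p$. Summing over $q$ proves the assertion.

**Step 3. First moments.** Let $\mathfrak b$ be an ideal containing a positive integer at most $e^{2k}$. There are at most $(\operatorname{Nm}\mathfrak b)^m$ maps $\Xi$ modulo 1 with annihilator $\mathfrak b$. For those allowed by Step 2, each column satisfies its equations with probability at most $1/\operatorname{Nm}\mathfrak b+e^{-cr^2}$. Such characters of $T$ come in orbits of size $|(\mathcal O/\mathfrak b)^\times|\ge\operatorname{Nm}\mathfrak b/(Ck)^\ell$. So one of them exists with probability at most $Ck^\ell(\operatorname{Nm}\mathfrak b)^{-u-1}$.

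Comparison with the maximal order shows that there are at most $n^CY(1+\log Y)^\ell$ ideals of norm at most $Y$. Summing over $\mathfrak b$ excludes characters of order in $(e^k,e^{2k}]$. With Step 1, the exponent of $T$ is at most $e^k$. If $u=K$, summing over maximal ideals gives $T=0$.

Finally, $\dim T/\mathfrak mT\ge k$ has probability at most $n^k(1-\alpha)^{k^2}$. This can be summed over the at most $\ell e^k$ remaining maximal ideals. ∎

## 4. The marked cokernel and its deficiency

### 4.1. States

Extend $A$ to an i.i.d. matrix of size $n+k^5$. Indices above $n-2k^{12}$ are *special*. Time $m$ runs from $m_0=n-k^{12}$ to $n$. At time $m$, let $M$ be the upper-left $m\times m$ corner of $A-x$. Indices above $m$ are *future*, and we put $\Pi=(m-K,m]$.

For future $i,j$, let $\mathbf r_i$ and $\mathbf c_j$ be the first $m$ entries of row $i$ and column $j$, and let $z_{ij}=(A-x)_{ij}$. For $i,j\in\Pi$, define the *basis* rows and columns by $\mathbf r_i=-e_i^T$ and $\mathbf c_j=e_j$. Put $z_{ij}=0$ if either index is in $\Pi$. Set
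$$S_{ij}=z_{ij}-\mathbf r_iM^{-1}\mathbf c_j\in\mathcal O_{\mathbb Q}=\mathcal O\otimes\mathbb Q.$$

The *state* $\mathfrak s$ with row set $\mathcal I$ and column set $\mathcal J$ consists of:

- $G=\operatorname{Cok}M$ and $d=\det M$, so that $|G|=|\operatorname{Nm}d|$;
- the homomorphisms $\chi_i=\mathbf r_iM^{-1}:G\to\mathcal O_{\mathbb Q}/\mathcal O$, for $i\in\mathcal I$;
- the classes of $\mathbf c_j$ in $G$, for $j\in\mathcal J$;
- the matrix $S_{\mathcal I\times\mathcal J}$.

We label $G$ by a uniformly random isomorphism with a fixed model, and write $[\mathfrak s]$ for the isomorphism class. If $d$ is a zero divisor, we use $G=0$, $d=1$, $S=0$ instead. Almost always this does not happen, and all $|S_{ij}|\le e^{Ck}$.

Each column $j$ gives a *mark* in
$$\Gamma=\{(g,s)\in G\times\mathcal O_{\mathbb Q}^{\mathcal I}:s_i+\chi_i(g)\in\mathcal O\text{ for all }i\}.$$
We call $s=s(\gamma)$ the real part of $\gamma\in\Gamma$. The group $\Gamma$ has $|G|$ elements per unit volume of real parts. The elements $(0,e_i)$ form its *frame*.

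Equivalently, $\Gamma$ is the cokernel of the submatrix of $A-x$ with rows $[m]\cup\mathcal I$ and columns $[m]\setminus\mathcal I$. In this description the mark of a future column is that column, and the mark of a basis column is $e_j$. The frame consists of $e_i$ for future $i\in\mathcal I$, and of column $i$ for $i\in\mathcal I\cap\Pi$.

The characters of $\Gamma$ are therefore solutions modulo 1 that vanish on the other rows. Linear forms $\beta$ in the real parts correspond to solutions $\Xi_\beta$, and $n^{-C}|\beta|\le|\Xi_\beta|\le e^{Ck}|\beta|$.

By Proposition 3.2, the lattice dual to $s(\Gamma)$ almost always has no nonzero vector shorter than $e^{k_7-Ck}$. By transference [1], $s(\Gamma)$ has covering radius at most $e^{-k_7/2}$. Hence, for any $e^{k_6}$-Lipschitz function $u$ supported in a ball of radius $e^{Ck}$,
$$|G|^{-1}\sum_{\gamma\in\Gamma}u(s(\gamma))=\int u+O(e^{-k_7/3}).\tag{4.1}$$
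The same argument applies to cosets of $\nu\Gamma$ for $\nu\le e^{k_1}$.

Put $\operatorname{cap}_\eta=|\mathcal I|h_\eta+\mathbf E\log|G|$. For a mark $Y$, write $Y^\eta=s(Y)^\eta$. All noise scales below lie in $[e^{-k_5},e^{-k_2}]$. If $\mathcal W$ determines $\Gamma$, then Gibbs and (4.1) give
$$\operatorname{cap}_\eta-H(Y|Y^\eta,\mathcal W)=h(Y^\eta|\mathcal W)+\mathbf E\log|G|-H(Y|\mathcal W)\gtrsim0.\tag{4.2}$$
This quantity is nondecreasing in $\eta$.

### 4.2. Fresh columns

Let $\mathcal I^+\supset\mathcal I$ consist of the future rows together with $\mathcal I\cap\Pi$, and put $V_j=(S_{ij})_{i\in\mathcal I^+}$. For a future column $j$, let $\mathcal E_j$ consist of the labeling, all entries except the non-special entries of column $j$, and all noise attached to other data.

**Lemma 4.1.** *Let $Y$ be the mark of a future column $j$, let $R_j=V_j^\tau$, and let $\eta\le\tau e^{-k}$. For every function $\mathcal W$ of $\mathcal E_j$,*
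$$h(Y^\eta|R_j,\mathcal W)\approx|\mathcal I|h_\tau.$$
*This remains true after conditioning on the special entries of the future columns.*

*Proof.* The upper bound is Gibbs. For the lower bound we may take $\mathcal W=\mathcal E_j$.

By Proposition 3.2, the conditional Fourier transform of $V_j$ is almost always at most $e^{-cr^2}$ for $n^C\le|\beta|\le e^{k_6}$. By Fourier inversion, the densities of $V_j^\eta$ and $V_j^\tau$ differ everywhere by at most $e^{-k_2}$. Both are concentrated on a ball of volume $e^{Ckk_1}$, so their entropies differ negligibly. Consequently,
$$h(V_j^\eta|V_j^\tau,\mathcal E_j)=h(V_j^\eta|\mathcal E_j)+h(V_j^\tau|V_j^\eta,\mathcal E_j)-h(V_j^\tau|\mathcal E_j)\gtrsim|\mathcal I^+|h_\tau.$$
Subtract the Gibbs bound for the coordinates outside $\mathcal I$. ∎

Suppose that $\mathcal W$ consists of $R_j$ and a function of $\mathcal E_j$ that determines $\Gamma$. Define
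$$D(Y|\mathcal W)=\operatorname{cap}_\tau-H(Y|\mathcal W)\gtrsim0.$$
Lemma 4.1 gives
$$H(Y|Y^\eta,\mathcal W)\approx\operatorname{cap}_\eta-D(Y|\mathcal W),\qquad I(Y^\eta;\mathcal E_j|R_j)\approx0.\tag{4.3}$$

### 4.3. The potential

Let $\kappa=\prod_{\mathfrak m}\prod_{i\ge2}(1-\operatorname{Nm}\mathfrak m^{-i})$, where $\mathfrak m$ runs over the maximal ideals of $\mathcal O$. Put $\mathfrak s^\eta=(d^\eta,S^\eta_{\mathcal I\times\mathcal J})$, where the noise on $d$ is multiplicative: $d^\eta=(1+\eta\mathbf g)d$.

For a state with $a$ columns and $b$ rows, and side information $R$, define the *deficiency*
$$\Delta_\eta(\mathfrak s|R)=(1+ab)h_\eta+\mathbf E\log\frac{|\operatorname{Aut}G|\,|G|^{a+b}}\kappa-H(\mathfrak s|\mathfrak s^\eta,R).$$
Replacing $\mathfrak s$ by $[\mathfrak s]$ in the entropy, and $\operatorname{Aut}G$ by $\operatorname{Aut}\mathfrak s$, gives the same number. It follows that $\Delta$ is unchanged by transposition, since $\operatorname{Cok}M^T=\operatorname{Hom}(G,\mathcal O_{\mathbb Q}/\mathcal O)$.

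Replacing $R$ by something simulated from it can only decrease $\Delta$, up to a negligible error. By the chain rule, adding a mark $Y$ gives
$$\Delta_\eta(\mathfrak s,Y|R)-\Delta_\eta(\mathfrak s|R)=\operatorname{cap}_\eta-H(Y|Y^\eta,\mathfrak s,R)+I(\mathfrak s;Y^\eta|\mathfrak s^\eta,R)\gtrsim0.\tag{4.4}$$
If $Y$ is a future column and $R$ contains $R_j$, then by (4.3) this increment is $\approx D(Y|\mathfrak s,R)$.

Let $\mathcal C_m$ be the collection of entries $A_{ij}$ with $i,j$ special and $\max(i,j)>m$. Put
$$\tau_m=\exp(-2k_2+3k^2(m-m_0)),\qquad\eta_m=\exp(-k_3-k^2(m-m_0)),$$
$$R_m=\big(\mathcal C_m,(S_{ij}^{\tau_m})_{i,j>m}\big).$$

**Lemma 4.2.** *Let $\mathfrak s$ be a state at time $m-K$ whose row and column sets contain $\Pi$ and otherwise consist of indices above $m$. Let $\mathfrak s'$ be the state at time $m$ with the same index sets. Then*
$$\Delta_{\eta_m}(\mathfrak s'|R_{m-K})\lesssim\Delta_{\eta_{m-K}}(\mathfrak s|R_{m-K}).$$
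*Moreover, for $m-K\le m'<m$, the time-$m$ values $S_{ij}$ with $i,j>m'$ can be simulated from $R_{m'}$ at any noise scale at least $\tau_{m'}e^{k^2}$.*

*Proof.* The two states have the same module $\Gamma$. They differ by exchanging $K$ frame elements with $K$ marks. So $[\mathfrak s]$ and $[\mathfrak s']$ determine each other and have the same automorphisms. Their real data are related by
$$\psi:\left(d,\begin{pmatrix}S_{11}&S_{12}\\S_{21}&S_{22}\end{pmatrix}\right)\mapsto\left(d\det S_{11},\begin{pmatrix}S_{11}^{-1}&S_{11}^{-1}S_{12}\\-S_{21}S_{11}^{-1}&S_{22}-S_{21}S_{11}^{-1}S_{12}\end{pmatrix}\right),$$
where $S_{11}=S_{\Pi\times\Pi}$.

The matrix $S_{11}^{-1}$ is a corner of $M^{-1}$. So, with $d$ measured multiplicatively, the first two derivatives of $\psi^{\pm1}$ are almost always at most $e^{Ck}$. The same holds for a shorter block. Applying $\psi$ to the noisy data and adding more noise proves the second claim.

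The Jacobian of $\psi$ is $|\operatorname{Nm}\det S_{11}|^{-a-b}=(|G|/|G'|)^{a+b}$. Write $\eta=\eta_{m-K}$ and $\eta'=\eta_m$. Apply Gibbs with the Gaussian centered at $\psi(\mathfrak s^\eta)$ whose covariance is $\eta^2D\psi D\psi^T$. This gives
$$I([\mathfrak s];\mathfrak s'^{\eta'}|\mathfrak s^\eta,R_{m-K})\lesssim(1+ab)(h_\eta-h_{\eta'})+(a+b)\mathbf E\log(|G|/|G'|).$$
The left side bounds the loss of conditional entropy in passing from $\mathfrak s^\eta$ to $\mathfrak s'^{\eta'}$. The right side cancels the changes in the other two terms of $\Delta$. ∎

## 5. Exchanging a basis column for a fresh column

Write $\langle f\rangle=\sum_{0\le a\le k^4}k^{-3}(1-k^{-3})^af(a)$. If $0\lesssim f\le n^C$ and $q\le K$, then
$$\langle f(a+q)-f(a)\rangle\lesssim2qk^{-3}\langle f\rangle.\tag{5.1}$$

Fix a time $m$, and put $\eta=\eta_m$ and $\Delta=\Delta_\eta$. Let $W_0$ be a state with $\mathcal I\cap\Pi\in\{\varnothing,\Pi\}$ and at most $k^5/2$ columns. Let $W_a$ be obtained from it by adding $a$ future columns.

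Let $\tau_{m-K}\le\tau'\le\tau e^{-k^2}$ and $\tau\le\tau_m$. Let $R$ consist of $\mathcal C_m$, the $V_j^\tau$ for all future $j$, and the $V_j^{\tau'}$ for the basis columns of $W_0$. Let $e$ be the mark of another basis column $i$, and put $R_e=V_i^{\tau'}$.

We assume that $i$ belongs to a *pool*. This is a set of at least $k$ special indices, all at most $m$, which contains no column of $W_0$ and is either contained in $\mathcal I$ or disjoint from it. Permuting the pool in rows and columns simultaneously preserves the law of $(W_a,R)$, up to relabeling. The future columns are also exchangeable, since their shifts by $x$ are known translations.

**Proposition 5.1.** *Let $D(a)=D(Y|W_a,R)$ for a new future column $Y$, and put $\theta=(\log n)^{-4}$. Then*
$$\langle\Delta(W_{a+1}|R)\rangle\lesssim\langle\Delta(W_a,e|R,R_e)\rangle-\theta\langle D\rangle.$$

*Proof.* Put $\Phi(a)=\Delta(W_a,e|R,R_e)-\Delta(W_a|R)\gtrsim0$. By (4.4), we must show that $\langle\Phi-D\rangle\gtrsim\theta\langle D\rangle$.

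Let $c_0\le c_1\le\cdots$ list the numbers $1,2,\dots,2^J$, each repeated $\lceil\log^2n\rceil+1$ times. Let $q=O(\log^3n)$ be three times the length of this list. Fix $a$, put $\mathcal W=(W_a,R)$, and let $Y_1,\dots,Y_q$ be new future marks.

**Step 1. Approximate independence.** By (4.4) and exchangeability,
$$I(Y_1;e,R_e|\mathcal W)\approx\Phi(a+1)-\Phi(a),\qquad I(Y_2;Y_1|\mathcal W)=D(a+1)-D(a).$$
Put
$$\mathcal T=\Phi(a+2)-\Phi(a)+q\big(D(a+q)-D(a)\big).$$
Up to a negligible error, $\mathcal T$ bounds $I(Y_1,Y_2;e,R_e|\mathcal W)$. It also bounds the information between any two disjoint groups of the $Y_j$, given $\mathcal W$. By (5.1),
$$\langle\mathcal T\rangle\lesssim Cq^2k^{-3}\langle\Phi+D\rangle.$$
Write $E=C(k^{-1/4}D+\mathcal T)$, where $C$ may grow from line to line.

**Step 2. Small doubling.** Let $\eta\ge\zeta_1\ge e^{k^2}\zeta_2\ge e^{2k^2}\zeta_3$. Put $Y=Y_1$, $Y'=Y_2$ and $\mathcal U=(\mathcal W,Y^{\zeta_1},Y'^{\zeta_3})$. We claim that
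$$I(Y+Y';Y'|\mathcal U)\lesssim2(\Phi-D)+E.\tag{5.2}$$

Condition on the entries of these two columns in the rows of the pool. The left side of (5.2) is a symmetric function of those entries, and so are the deficiencies of $Y$ and $Y'$. By Lemma 2.1, it suffices to bound the left side by $\Phi-D+E$ on the event that both entries in row $i$ are $0$. Conditioning on this event multiplies the bounds of Step 1 by at most $\alpha^{-2}$.

Put $\mathcal U'=(\mathcal U,e^{\zeta_2},R_e)$. On this event we have
$$\begin{aligned}H(Y+e|\mathcal U')&\lesssim\operatorname{cap}_{\zeta_1}-D+E,&H(Y|Y',\mathcal U)&\gtrsim\operatorname{cap}_{\zeta_1}-D-E,\\H(e+Y'|\mathcal U')&\lesssim\operatorname{cap}_{\zeta_2}-D+E,&H(e|Y',\mathcal U')&\gtrsim\operatorname{cap}_{\zeta_2}-\Phi-E.\end{aligned}$$

For the two upper bounds, note that adding $e$ changes the entry in row $i$ from $0$ to $1$. Adding the corresponding noisy observations simulates the observations of the modified column. Now apply (4.3) and Lemma 2.1.

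The first lower bound follows from (4.3), Lemma 2.1 and Step 1. For the second, (4.2) and (4.4) give
$$H(e|e^{\zeta_2},R_e,\mathcal W)\ge\operatorname{cap}_{\zeta_2}-\Phi.$$
This entropy changes negligibly when we specify the two entries in row $i$, because their effect on $R$ can be simulated by adding multiples of $R_e$. Step 1 then lets us condition on $Y$ and $Y'$.

The second row of estimates gives $I(e+Y';Y'|\mathcal U')\lesssim\Phi-D+E$. By data processing and Step 1,
$$H(Y+Y'|\mathcal U)\lesssim H(Y+e+Y'|\mathcal U')+E\lesssim H(Y+e|\mathcal U')+I(e+Y';Y'|\mathcal U')+E.$$
Subtracting $H(Y|Y',\mathcal U)$ and using the first row proves (5.2).

**Step 3. Dilates.** Now put $\zeta_j=\eta e^{-2k^2j}$. From here on, condition every entropy on $\mathcal U=(\mathcal W,Y_1^{\zeta_1},\dots,Y_q^{\zeta_q})$. Put $g=2(\Phi-D)+E$. Up to negligible errors, $g$ bounds $I(Y_i+Y_j;Y_j)$ for all $i<j$, and it bounds the information between disjoint groups of marks.

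Take $u=Y_{i+1}$, $u'=Y_{i+2}$ and $j=i+3$. Then
$$H(Y_i+u+u')\lesssim H(Y_i+u)+I(u+u';u')+g\lesssim H(Y_i)+3g,$$
$$I(Y_i+u+u'+2Y_j;Y_j)\le I(Y_i,u+Y_j,u'+Y_j;Y_j)\lesssim4g.$$
Therefore
$$H(Y_i+2Y_j)\lesssim H(Y_i+u+u'+2Y_j)+g\lesssim H(Y_i)+8g,$$
and so $I(Y_i+2Y_j;Y_j)\lesssim9g$.

Put $Z_l=Y_{3l+1}$ and $\Sigma_l=\sum_{i\le l}c_iZ_i$. Since $c_{l+1}/c_l\in\{1,2\}$,
$$H(\Sigma_{l+1})-H(\Sigma_l)\le I(\Sigma_{l+1};Z_{l+1})\lesssim I\big(Z_l+\tfrac{c_{l+1}}{c_l}Z_{l+1};Z_{l+1}\big)+g\lesssim10g.$$
The full sum $\Sigma$ thus satisfies $H(\Sigma)\lesssim\operatorname{cap}_{\zeta_1}-D+10qg$.

Lemma 5.2 below shows that $H(\Sigma)\gtrsim\operatorname{cap}_{\zeta_1}$. Hence $D\lesssim20q(\Phi-D)+10qE$. Averaging over $a$ and using Step 1 gives $\langle D\rangle\lesssim50q\langle\Phi-D\rangle$. This proves the proposition. ∎

**Lemma 5.2.** *In the notation of Step 3, $H(\Sigma|\mathcal U)\gtrsim\operatorname{cap}_{\zeta_1}$.*

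*Proof.* Call the future rows outside $\mathcal I$ *hidden*. Freeze the labeling and all entries, except the non-special entries of the hidden rows and of the columns $Z_l$. Let $p$ be the law of $\Sigma$ given the frozen data and the noisy observations in $\mathcal U$. It suffices to bound $\mathbf EH(p)$ from below.

**Step 1. The Fourier transform.** There are $O(k_1^2)$ real observations. They have size at most $e^{Ck}$ and noise scale at least $e^{-2k_3}$. So, almost always, the supremum of their likelihood is at most $e^{k_4}$ times their marginal density.

Given the hidden rows, the likelihood contains a Gaussian function of the real data of each $Z_l$. Expanding these Gaussians in Fourier integrals gives, for every character $\Xi$ of $\Gamma$,
$$|\hat p(\Xi)|\le e^{k_4}\,\mathbf E\prod_l\big|\phi_0(c_l\xi_1+\Xi_{\beta_l}(1))\big|.\tag{5.3}$$
Here $\phi_0$ involves only the non-special coordinates. The expectation is over unconditioned hidden rows and Gaussian linear forms $\beta_l$ on $\mathcal O_{\mathbb R}^{\mathcal I^+}$. Except with probability $e^{-n}$, all $|\Xi_{\beta_l}|\le L=e^{4k_3}$.

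Normalize Haar measure on the dual of $\Gamma$ to have mass $|G|$. The *major arcs* are the characters $\Xi_\beta$ with $\beta$ supported on $\mathcal I$ and $|\beta|\le e^{5k_3}$. Their measure is at most $e^{k_4}$.

Split the product in (5.3) as $P_1P_2$, where $P_1$ has one factor for each coefficient $1,2,\dots,2^J$. Square (5.3) by taking two independent copies of the hidden rows and of the $\beta_l$.

**Step 2. The factor $P_1$.** We claim that, except with probability $O(e^{-cn})$, every $\Xi$ outside the major arcs has $P_1\le e^{-cr^2}$ in at least one of the two copies.

If $P_1$ is larger in a given copy, Proposition 3.3 shows that $\Xi$ is congruent to a solution of norm at most $2L$. This solution is integral on the hidden rows. It is nonzero there, since otherwise $\Xi$ would lie in the major arcs.

Suppose this happens in both copies. The difference of the two solutions is then a nonzero integer-valued solution of norm at most $4L$, for the matrix that has the non-special columns and both sets of hidden rows. That matrix has i.i.d. entries, so Proposition 3.2 excludes this. By Markov's inequality, the claim holds for almost all frozen data.

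**Step 3. The factor $P_2$.** We claim that $\int P_2^2\le e^{k_4}$. The shifts $\Xi_{\beta_l}(1)$ only multiply the underlying measures by unimodular functions. By Parseval, we may therefore remove them.

If $\|u\|>2^{-J}$, then $\|2^lu\|\ge1/4$ for some $l\le J$, and each coefficient occurs at least $\log^2n$ times. Hence
$$P_2^2\le\prod_{i\text{ non-special}}\big(\mathbf 1[\|\xi_{1,i}\|\le2^{-J}]+e^{-c\log^2n}\big).$$

Characters with a given restriction to the frame form a coset of the dual of $G$. On that dual, $\xi_1F(A_{[m]\times[m]})\equiv0$. So distinct members of the coset have vectors $\xi_1$ at sup distance at least $n^{-C}$. At most $n^{C(s+k_1)}$ of them can be within $2^{-J}$ of zero on all but $s$ specified non-special coordinates. Expanding the product proves the claim.

**Step 4. Entropy.** By Cauchy–Schwarz and Steps 2 and 3, the integral of $|\hat p|^2$ outside the major arcs is at most $e^{-cr^2}$.

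Put $\zeta=e^{-k_5}$. Convolve $p$ with $|G|^{-1}$ times the Gaussian density of scale $\zeta$ in the real part, and call the result $p_*$. By (4.1), the Fourier multiplier is bounded, and equals $1+O(e^{-k_5/2})$ on the major arcs. The measure $p$ is supported on at most $|G|e^{Ckk_1}$ points. Parseval and Cauchy–Schwarz now show that $\|p-p_*\|_1$ is negligible.

The function $|G|p_*$ is the conditional density of $\Sigma^\zeta$, evaluated at the real part. By (4.1), $\mathbf EH(p)$ is approximately $\mathbf E\log|G|$ plus the conditional differential entropy of $\Sigma^\zeta$.

Let $j$ be the column of $Z_0=Y_1$. Conditioning further on $\mathcal E_j$, the latter entropy is at least
$$h(Y_1^\zeta|Y_1^{\zeta_1},R_j,\mathcal E_j)\ge h(Y_1^\zeta|R_j,\mathcal E_j)+|\mathcal I|h_{\zeta_1}-h(Y_1^{\zeta_1}|R_j,\mathcal E_j)\approx|\mathcal I|h_{\zeta_1},$$
by Lemma 4.1. ∎

## 6. Proof of the main theorem

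### 6.1. States with one row

A state with one row and no column is equivalent to a triple $(X,\det,Y)$. Here $X=\Gamma$, the map $\det:X\to\mathcal O$ is $d$ times the real part, and $Y$ is the frame element. The module $X$ is presented by a matrix with one more row than columns, and $\det$ is given by its maximal minors.

Let $T$ be the cokernel of the transposed matrix. In the cases below, $T$ is almost always small, by Proposition 3.5. Over a local ring, presentations of $T$ of the same size are equivalent. So $T$ determines $(X,\det)$ up to isomorphism.

Identify $(X,\det)$ with a fixed model $X_T$ by a uniformly random isomorphism. The image of $\det$ is an ideal $\mathfrak a_T$. Its kernel has order $\operatorname{Nm}\mathfrak a_T$, because $|X/\mathcal OY|=|\operatorname{Nm}\det Y|$.

Let $\pi$ be the law of $T$ for a Haar $K\times(K-1)$ matrix over $\widehat{\mathcal O}$.

**Lemma 6.1.** *If such a state $\mathfrak s$ has small $T$, then*
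$$\pi(T)\,\#\{Y\in X_T:(X_T,\det,Y)\simeq\mathfrak s\}=(1+O(2^{-K/2}))\frac\kappa{|\operatorname{Aut}\mathfrak s|}.$$

*Proof.* Take a Haar $K\times K$ matrix over $\mathcal O_p=\mathcal O\otimes\mathbb Z_p$, marked with its last basis row. We compute in two ways the density at $d$ of its determinant, on the event that its marked cokernel is isomorphic to that of $\mathfrak s$.

Given the first $K-1$ columns, the last one is Haar in $X_T\otimes\mathbb Z_p$. On this group $\det$ locally preserves measure. This gives the $p$-factor of the left side.

Alternatively, transpose the matrix. Let $\vartheta_p$ be the probability that $K-1$ random elements, together with the mark, generate the dual of $G_p$. Then there are $\vartheta_p|G_p|^{K-1}/|\operatorname{Aut}\mathfrak s_p|$ submodules of $\mathcal O_p^K$ with the required marked quotient.

Each of these is free, by Schanuel's lemma. It is spanned by the columns with probability $|G_p|^{-K}\operatorname{vol}\operatorname{GL}_K(\mathcal O_p)$. The determinant is then uniform on $d\mathcal O_p^\times$. So the density equals
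$$\frac{\vartheta_p\operatorname{vol}\operatorname{GL}_K(\mathcal O_p)}{|\operatorname{Aut}\mathfrak s_p|\operatorname{vol}\mathcal O_p^\times}.$$
Multiply over $p$. The dual of $G$ has at most $k+1$ generators and is supported at no more than $n^2$ maximal ideals, so $\prod\vartheta_p=1+O(2^{-K/2})$. ∎

Let $\nu_u(T,Y)$ be $\pi(T)$ times the density of $(1+\eta\mathbf g)\det Y$ at $u$, restricted to small $T$. Lemma 6.1 gives
$$\Delta_\eta(\mathfrak s|R)\approx h_\eta+\mathbf E\log\frac{|G|}{\pi(T)}-H(T,Y|d^\eta,R)\approx\mathbf E\,\mathrm{KL}\big(\mathcal L(T,Y|d^\eta,R)\,\big\|\,\nu_{d^\eta}\big).\tag{6.1}$$

For small $T$ we have $\operatorname{Nm}\mathfrak a_T\le e^{\ell k^2}$. By Corollary 3.4, almost always $|d(t)|\ge e^{3n}$ at every root $t$ of $F$. A Riemann sum therefore shows that $\nu_{d^\eta}$ has mass $\lesssim1$. Hence
$$\Delta_\eta(\mathfrak s|R)\gtrsim0.\tag{6.2}$$

Let $\mathfrak s_m^*$ be the state at time $m$ with the single basis row $m$. Its module $X$ is the cokernel of the first $m-1$ columns of $M$, and $Y$ is the last column.

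**Theorem 6.2.** *We have $\Delta_{\eta_n}(\mathfrak s_n^*|R_n)\lesssim0$.*

*Proof of Theorem 1.2, assuming Theorem 6.2.* Discard $R_n$, and put $\eta=\eta_n$. By (6.1) and Pinsker's inequality, $\nu_{d^\eta}$ has mean mass $\approx1$, and $(T,Y)$ is negligibly close in law to a sample from it.

In this sample, $T$ has law $\pi$ and is independent of $d^\eta$. The value $\det Y\in\mathfrak a_T$ has Gaussian weights of relative width $\eta$ around $d^\eta$. Given this value, $Y$ is uniform in its fiber.

The mesh of $\mathfrak a_T$ is negligible compared with the width of the Gaussian. So $\det Y$ may be replaced by the point of $\mathfrak a_T$ nearest to $(1+\sqrt2\eta\mathbf g)d$.

Finally, the first $n-K$ columns of $U$ are primitive with probability $1-O(2^{-K})$. Eliminating them leaves a Haar $K\times(K-1)$ matrix. Since the cokernel is $X/\mathcal OY$, the theorem follows with $\delta=\sqrt2\eta$. ∎

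### 6.2. The unmarked cokernel

Write $\Delta_m(a,b)$ for the deficiency of the time-$m$ state with $a$ future columns and $b$ future rows, given $R_m$. Write $D_m(a,b)$ for $D$ of a further column, given this state and $R_m$. It is nondecreasing in $a$. By transposition, the corresponding quantity for a further row is $D_m(b,a)$.

**Proposition 6.3.** *We have*
$$\Delta_m(0,0)\lesssim\Delta_{\eta_m}(\mathfrak s_m^*|R_m)\lesssim D_{m-1}(0,1)+\sum_{a<K}D_{m-K}(a,K).$$

*Proof.* The first inequality is (4.4), transposed.

**Step 1. The last column.** Put $\tau=\tau_{m-1}$ and $\eta=\eta_m$. Let $\mathcal Z$ consist of $R_{m-1}$ and of $d_{m-1}$ with multiplicative noise of scale $\tau e^{-k^2}$. We may replace $R_m$ by $\mathcal Z$.

We have $d_m=d_{m-1}s$, where $s$ is the real part of $Y$ at time $m-1$. The value $s$ is observed in $R_{m-1}$ at scale $\tau$. So Gibbs gives
$$I(T,Y;d_m^\eta|\mathcal Z)\lesssim h_\tau-h_\eta-\mathbf E\log|\operatorname{Nm}s|.$$
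The time-$(m-1)$ state with row $m$ determines $X$ and $d_{m-1}$. Therefore
$$H(T,Y|\mathcal Z)\ge H(T|\mathcal Z)+h_\tau+\mathbf E\log|G_{m-1}|-D_{m-1}(0,1).$$
By (6.1),
$$\Delta_\eta(\mathfrak s_m^*|R_m)\lesssim D_{m-1}(0,1)-\mathbf E\log\pi(T)-H(T|\mathcal Z).$$

**Step 2. The module $T$.** Let $\mathcal W$ consist of $R_{m-K}$ and the time-$(m-K)$ state with rows $\Pi$ and no columns. Then $\mathcal Z$ can be simulated from $\mathcal W$. By Proposition 3.5, the module $\Gamma$ of this state is almost always locally free of rank $K$. The module $X$ is its quotient by the next $K-1$ marks, which we denote by $\mathbf Y$.

Give each mark the weight $|G|^{-1}$ times the Gaussian density of scale $\tau_{m-K}$ about its observed real part. Let $Q$ be the product weight. By the definition of $D$,
$$-\mathbf E\log Q(\mathbf Y)-H(\mathbf Y|\mathcal W)=\sum_{a<K-1}D_{m-K}(a,K).$$

We claim that, for each small $T_0$, the $Q$-mass of $\{T\simeq T_0\}$ is at most $(1+O(e^{-k/2}))\pi(T_0)$. Let $\nu$ be the exponent of $T_0$. The indicator of this event is at most
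$$\mathbf 1[T/\nu^2T\simeq T_0]\Big(\sum_{\substack{b\le e^k,\ (b,\nu)=1\\T/pT\ne0\text{ for all }p\mid b}}\operatorname{M\ddot ob}(b)\Big)^2.$$
Each term of the expanded square depends only on $\mathbf Y$ modulo an integer at most $e^{4k}$. By (4.1), we may replace $Q$ by Haar measure.

Under Haar measure the primes are independent, and $T/pT\ne0$ has probability $\pi_p\le2\ell/p^2$. The expanded square has mean $\prod_{p\nmid\nu}(1-\pi_p)+O(e^{-k/2})$, and this product is bounded below. The claim follows.

Apply Gibbs to $H(\mathbf Y|T,\mathcal W)$, with weights proportional to $Q/\pi(T)$. We obtain
$$-\mathbf E\log\pi(T)-H(T|\mathcal W)\lesssim\sum_{a<K-1}D_{m-K}(a,K).$$
Together with Step 1, this proves the proposition. ∎

### 6.3. Contraction

Put
$$\Psi_m=\langle\Delta_m(a+K,b+K)\rangle_{a,b},\qquad g_m(f)=\langle D_m(a,f)\rangle_a,\qquad\bar g_m=\langle g_m(b+K)\rangle_b.$$

**Proposition 6.4.** *We have $\Psi_m\lesssim\Psi_{m-K}-\theta\bar g_m$. Moreover, for $0\le f\le K$,*
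$$\langle\Delta_m(f,b+K)\rangle_b\lesssim\Psi_{m-K}-\theta g_m(f).$$

*Proof.* Apply Lemma 4.2. This gives time-$m$ states with $K$ basis rows, $K$ basis columns, $b$ future rows and $a$ future columns. Retain the real data of the basis columns at scale $\tau_{m-K}e^{k^2}$, and that of the future columns at scale $\tau_{m-K}e^{2k^2}$.

**Columns.** Discard $k$ basis columns and their real data. By (4.4) this costs nothing, and their indices form a pool contained in $\mathcal I$. Exchange the other $K-k$ basis columns one at a time, using Proposition 5.1. Then add $k$ further future columns.

Let $D^\circ(a)$ be $D$ of a fresh column when there are $a$ future columns and no basis columns or their real data. Additional conditioning increases $D$. So the exchanges gain at least $\theta(K-k)\langle D^\circ\rangle$. The additions cost at most
$$k\langle D^\circ(a+K)\rangle\lesssim2k\langle D^\circ\rangle.$$
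Since $\theta(K-k)\ge2k$, the mean deficiency has not increased. There are now $a+K$ future columns. For the second assertion, discard all but $f$ of them.

**Rows.** Coarsen the data with two future indices to scale $\tau_m$, and transpose. Exchange all $K$ basis rows, using Proposition 5.1. The pool now consists of the index being exchanged and the special indices at most $m-K$. By the monotonicity of $D_m$, the last exchange gains at least $\theta\bar g_m$ in the first case and $\theta g_m(f)$ in the second. ∎

*Proof of Theorem 6.2.* Put $\omega_m=\Psi_{m-K}-\Psi_m$. By Proposition 6.4, $\omega_m\gtrsim\theta\bar g_m\gtrsim0$. Adding columns one at a time shows that, for $f\le K$,
$$\Psi_m-\langle\Delta_m(f,b+K)\rangle_b\lesssim2k^3\bar g_m.$$
The second part of Proposition 6.4 then gives
$$g_m(f)\lesssim k^4\omega_m\qquad(0\le f\le K).\tag{6.3}$$

Add rows and then columns to the unmarked state. With Proposition 6.3 and (6.3), we get
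$$\Psi_m\lesssim\Delta_m(0,0)+2k^3(g_m(0)+\bar g_m)\lesssim k^8(\omega_m+\omega_{m-1}+\omega_{m-K}).$$

Let $\Theta_m=\sum_{0\le i<K}\Psi_{m-i}$. Then $\Theta_{m-1}-\Theta_m=\omega_m$, so
$$\Theta_m\lesssim3k^8(\Theta_{m-2K-1}-\Theta_m).$$
Thus $\Theta_m$ contracts by the factor $1-1/(3k^8+1)$ every $2K+1$ steps, up to a negligible error. It starts below $n^C$, and about $k^{12}$ steps are available. Hence $\Theta_m\lesssim0$ for $m\ge n-k^3$.

On the other hand, $\Psi_m\gtrsim\Delta_m(0,1)\gtrsim0$, by (4.4) and (6.2). So $\omega_{n-1}$ and $\omega_{n-K}$ are negligible. By (6.3), so is the upper bound in Proposition 6.3 at $m=n$. ∎

## 7. Proofs of the corollaries

We use the Siegel–Walfisz theorem in the following form. Fix $B$. In progressions to moduli at most $(\log Z)^B$, the primes up to $Z$ are equidistributed among the reduced classes, and $\lambda$ has mean zero. The errors are $O(Z\exp(-c\sqrt{\log Z}))$. Mitsui [13] proved the corresponding statement for Gaussian primes in annular sectors, with $Z$ the norm.

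By Corollary 3.4, our values almost always have $\log Z\asymp n\log n$. So all moduli up to $n^C$ are allowed. Since $\delta\ge\exp(-n^{1/10})$, these errors are negligible on boxes of relative side $\delta^2$. On such boxes the density of $(1+\delta\mathbf g)d$ is essentially constant. We may also assume $\operatorname{Nm}\mathfrak a\le e^n$, by the proof of Theorem 1.2.

*Proof of Corollary 1.3.* Take $F=\prod(x-t_i)$. If $\mathfrak a\ne\mathcal O$, then some $d'(t_i)$ has a prime factor at most $e^n$, and so is not prime. We have $\mathfrak a=\mathcal O$ with probability
$$\prod_p\prod_{i\ge2}(1-p^{-i})^{\nu_p}+O(2^{-n}).$$
In that case, evaluation embeds $\mathcal O$ in $\mathbb Z^\ell$ with index at most $n^C$. The density of prime tuples is
$$\prod_p(1-p^{-1})^{\nu_p-\ell}\prod_i\frac1{\log|d(t_i)|}.$$
Finally, $\log|d(t_i)|=\frac12n\log n+O(n)$ almost always. ∎

*Proof of Corollary 1.4.* The norm $\operatorname{Nm}\mathfrak a$ is tight, uniformly in $F$ of a given degree. Indeed, $p$ divides it with probability $O(p^{-2})$. For fixed $p$, the valuation of a maximal minor is tight at each root of $F$, because the constant terms of the entries of $U$ are uniform in $\mathbb Z_p$.

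Given $\mathfrak a$ and the other coordinates, $d'(t_1)$ varies in a progression of modulus at most $n^C\operatorname{Nm}\mathfrak a$. So $\mathbf E\prod_i\lambda(\chi_A(t_i))=o(1)$, uniformly over distinct $|t_i|\le2\sqrt n$. Apply this with $2l$ shifts to the second moment of the average. ∎

*Proof of Corollary 1.5.* Put $z=\frac14\log n$ and $\Lambda(w)=\frac\pi4\mathbf 1[w\text{ is prime}]\log\operatorname{Nm}w$. Let $u_p$ be the indicator of the units of $\mathbb Z[i]/p$, normalized to have mean one. Put $\Lambda_z=\prod_{p\le z}u_p$.

The function $\Lambda_z(\chi_A(t))$ has period $Q=\prod_{p\le z}p\le n^{0.3}$ and mean $\mathfrak S$. So its sum over $\mathcal D$ is $(\mathfrak S+o(1))|\mathcal D|$.

For distinct $t,t'\in\mathcal D$, apply Theorem 1.2 to the quartic $F$ with roots $t,\bar t,t',\bar t'$. Consider the four expectations
$$\mathbf E\,\Lambda'(\chi_A(t))\Lambda''(\chi_A(t')),\qquad\Lambda',\Lambda''\in\{\Lambda,\Lambda_z\}.$$
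An argument of $\Lambda$ can be prime only if $\mathfrak a$ surjects onto the corresponding ring $\mathbb Z[t]$ or $\mathbb Z[t']$. An argument of $\Lambda_z$ matters only modulo $Q$. So only moduli at most $n^C$ occur.

By Mitsui's theorem, each expectation equals the corresponding product of local Haar expectations, up to a negligible error. Here $\Lambda$ contributes $u_p$ at every prime $p$.

The factors with $p\le z$ are the same in all four products, and their product is $O(\log^2z)$. Every factor is $1+O(p^{-2})$ if $p\nmid\operatorname{disc}F$, and $1+O(p^{-1})$ otherwise. The sum of $1/p$ over the primes $p>z$ dividing $\operatorname{disc}F$ is $o(1)$ for each pair. On average over pairs it is $O(1/z)$.

The diagonal terms, treated with $\ell=2$, contribute $O(|\mathcal D|n\log^2n)$. Hence
$$\mathbf E\Big|\sum_{t\in\mathcal D}(\Lambda-\Lambda_z)(\chi_A(t))\Big|^2=O\Big(|\mathcal D|^2\frac{\log^2z}z+|\mathcal D|n\log^2n\Big)=o(|\mathcal D|^2).$$
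Almost always $\log\operatorname{Nm}\chi_A(t)=(2+o(1))n\log X$ for all $t\in\mathcal D$. This gives the asymptotic formula. Averaging the same local factors over $t$, and over pairs $t,t'$, gives the moment bounds for $\mathfrak S$. ∎
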